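\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fb}{\mathbf{F}}
\newcommand{\nb}{\mathbf{n}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\jb}{\mathbf{j}}
\newcommand{\pb}{\mathbf{p}}
\newcommand{\Jb}{\mathbf{J}}
\newcommand{\Nb}{\mathbf{N}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Vb}{\mathbf{V}}
\newcommand{\Xb}{\mathbf{X}}
\newcommand{\ob}{\boldsymbol{\omega}}
\DeclareMathOperator{\curl}{curl}
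\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The de Gennes bound]{The de Gennes bound for magnetic Laplace and Steklov eigenvalues in simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the lowest Neumann eigenvalue of the Laplacian with constant magnetic field $b$ is strictly smaller than the half-plane energy $\Theta_0b$, in every bounded simply connected Lipschitz domain of the plane and for every $b>0$. This answers a question of L\'ena--Sundqvist (2026), who had treated the disk. We obtain the corresponding sharp bounds for all negative Robin parameters and for the magnetic Steklov problem. Finally, we show that the Neumann bound fails in some perforated disks. The inequality proposed for all domains by Colbois--L\'ena--Provenzano--Savo (2023) is therefore true without holes and false in general.
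\end{abstract}
\maketitle

\section{Introduction}

Saint-James and de Gennes \cite{SJdG} discovered that a flat boundary lowers the ground state energy of the magnetic Laplacian from the Landau level $b$ to $\Theta_0b$, where $\Theta_0\approx0.59$. This is the origin of surface superconductivity. In a smooth domain, the half-plane gives the leading term as $b\to+\infty$ of the lowest Neumann \cite{FH-b}, Robin \cite{K-jmp} and Steklov \cite{HN1,HKN} eigenvalues. The next terms involve the curvature and, as Helffer, Kachmar and Nicoleau \cite{HKN-flux} showed for the exterior of a disk, the magnetic flux.

These expansions give no information when the geometry varies on the scale $b^{-1/2}$. A basic question is whether the half-plane value remains an upper bound there. In physical terms, is a flat wall the least favorable boundary for the onset of superconductivity?

We show that the answer is yes for simply connected domains, with no restriction on the shape or on the field (Theorem~\ref{thm:main} and Corollary~\ref{cor:steklov}), and that it is no if holes are allowed (Theorem~\ref{thm:holes}). The results are summarized below.

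\begin{table}[h]
\centering
\begin{tabular}{llll}
\textbf{Domain}&\textbf{Problem}&\textbf{Lowest eigenvalue}&\\
\hline\\[-2mm]
Simply connected&Neumann&$<\Theta_0b$&Theorem~\ref{thm:main}\\
&Robin, $\gamma<0$&$<\Theta(\gamma)b$&Theorem~\ref{thm:main}\\
&Steklov&$<\hat\alpha b^{1/2}$&Corollary~\ref{cor:steklov}\\[1mm]
A perforated disk&Neumann&$>\Theta_0b$&Theorem~\ref{thm:holes}\\[1mm]
\hline
\end{tabular}
\end{table}

\subsection*{Problem formulation}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, with boundary $\Gamma$ and \emph{outward} unit normal $\nb$. For $b>0$ we set $\Fb(x)=\frac b2(-x_2,x_1)$. Given $\gamma\in\R$, the lowest magnetic Robin and Steklov eigenvalues are
\[
\begin{gathered}
\mu(\Omega,b,\gamma)=\inf_{u\in H^1(\Omega)}\frac{\|(-\ii\nabla-\Fb)u\|_\Omega^2+b^{1/2}\gamma\|u\|^2_\Gamma}{\|u\|_\Omega^2}\,,\\
\lambda(\Omega,b)=\inf_{u\in H^1(\Omega)}\frac{\|(-\ii\nabla-\Fb)u\|_\Omega^2}{\|u\|_\Gamma^2}\,,
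\end{gathered}
\]
where the norms are those of $L^2(\Omega)$ and $L^2(\Gamma)$. The Neumann problem is the case $\gamma=0$. In the half-plane the first infimum equals $\Theta(\gamma)b$, where
\begin{equation}\label{eq:Theta}
\Theta(\gamma)=\inf_{\zeta\in\R}\ \inf_{\|f\|_{L^2(\R_+)}=1}\Bigl(\int_0^{+\infty}\bigl(|f'|^2+(t-\zeta)^2|f|^2\bigr)\dd t+\gamma|f(0)|^2\Bigr).
\end{equation}
The de Gennes constant is $\Theta_0=\Theta(0)$. Its Steklov analogue $\hat\alpha\approx0.54$ is defined by $\Theta(-\hat\alpha)=0$; see \cite{HKN,HKN-flux}.

\subsection*{Simply connected domains}
Colbois, L\'ena, Provenzano and Savo \cite{CLPS} proved that $\mu(\Omega,b,0)<b$ always holds, and asked \cite[Open problem~1]{CLPS} for a proof of
\begin{equation}\label{eq:dG}
\mu(\Omega,b,0)<\Theta_0b
\end{equation}
for all $\Omega$. They obtained it for certain domains with a flat side, such as sub-graphs, and in non-strict form for self-tiling domains. In a simply connected domain, \eqref{eq:dG} is also known when $b|\Omega|$ is small \cite{FH-ineq,CLPS2} and, if $\Gamma$ is smooth, when $b$ exceeds a threshold depending on $\Omega$ \cite{FH-b}.

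The case of the disk was itself a conjecture \cite{CLPS,HL}, which L\'ena and Sundqvist settled recently \cite{LS1,LS2}. Kachmar and Sundqvist \cite{KS} proved the analogous inequality in infinite convex sectors. In \cite{LS2} it is asked whether \eqref{eq:dG} holds at every field strength for smooth simply connected domains, or at least for convex ones. Our main result answers this question.

\begin{theorem}[The de Gennes bound]\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded simply connected Lipschitz domain. For every $b>0$ and every $\gamma\leq0$,
\[
\mu(\Omega,b,\gamma)<\Theta(\gamma)\,b\,.
\]
In particular, \eqref{eq:dG} holds.
\end{theorem}

\begin{remark}\label{rem:main}~
\begin{enumerate}[i)]
\item The constant is optimal in each smooth domain, since $\mu(\Omega,b,\gamma)/b$ tends to $\Theta(\gamma)$ as $b\to+\infty$ \cite{FH-b,K-jmp}.
\item The theorem is false for $\gamma>0$. By the diamagnetic inequality, $\mu(\Omega,b,\gamma)$ is then at least of order $b^{1/2}$ as $b\to0^+$.
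\item In the exterior of a disk, the opposite inequality holds for $\gamma\le0$ and large $b$, whatever the Aharonov--Bohm flux \cite[Theorem~1.1]{HKN-flux}.
\item Fournais and Helffer \cite{FH-ineq} asked whether the disk maximizes $\mu(\Omega,b,0)$ among simply connected domains of given area. We do not settle that question. Theorem~\ref{thm:main} gives their inequality up to a factor that tends to $1$ as $b|\Omega|\to+\infty$, uniformly in the shape (Corollary~\ref{cor:FH}).
\end{enumerate}
\end{remark}

The choice $\gamma=-\hat\alpha$ gives the following bound, whose constant is optimal by \cite{HN1,HKN}.

\begin{corollary}[The bound for magnetic Steklov]\label{cor:steklov}
If $\Omega$ is a bounded simply connected Lipschitz domain, then $\lambda(\Omega,b)<\hat\alpha\,b^{1/2}$ for every $b>0$.
\end{corollary}

The usual trial states transplant the de Gennes ground state along the boundary. For a general shape this leaves curvature errors of no definite sign, and a phase that has to be matched with the flux. Our trial state is instead an exact solution of the eigenvalue equation at energy $\Theta(\gamma)b$, subject to a complex oblique boundary condition of index one. The coefficient in that condition is built from a scalar nonlinear equation in a square containing $\Omega$.

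Several ingredients have a history. Index theory was used to produce magnetic Neumann eigenvalues below the Landau level in \cite{FFGKS}. Weighted identities for the two Cauchy--Riemann derivatives are central to the work of Ammari and Qiu \cite{AQ} on Dirac operators. Our nonlinear equation resembles the penalized dam problem of \cite{BKS}. The transport equation of Subsection~\ref{sec:phase} is a variable coefficient form of the equation of the Prytz planimeter \cite{Foote}, and a monotone transport along the level curves of a Riemann map also appears in the work of Tang and Wang \cite{TW} on P\'olya's inequality.

\subsection*{Domains with holes}
The assumption on the topology cannot be removed, even though $\Fb$ carries no additional flux through the holes. This gives a negative answer to \cite[Open problem~1]{CLPS} in the generality in which it was posed.

\begin{theorem}[Failure in perforated disks]\label{thm:holes}
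For every $b>0$ there is a smooth domain $\Omega$, obtained by removing finitely many disjoint closed disks from a disk, such that $\mu(\Omega,b,0)>\Theta_0b$.
\end{theorem}

\subsection*{Organization}
\begin{itemize}
\item Section~\ref{sec:proof} constructs the trial state and proves Theorem~\ref{thm:main}.
\item Section~\ref{sec:appl} contains the consequences for the Steklov problem, the isoperimetric question and the third critical field.
\item Section~\ref{sec:holes} proves Theorem~\ref{thm:holes} by homogenization.
\end{itemize}
Since $\mu(\Omega,b,\gamma)=b\,\mu(b^{1/2}\Omega,1,\gamma)$, we take $b=1$ in Sections~\ref{sec:proof} and~\ref{sec:holes}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first extract some monotone functions from the half-line model. We then attach a trial state to a function $\tau$ on $\Omega$, which replaces the distance to the boundary, and to a phase $\theta$ on $\Gamma$. Its energy is controlled if $\tau$ and $\theta$ each satisfy a differential inequality. The two subsections that follow construct $\tau$ and $\theta$, and the last one excludes equality.

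Throughout, $\gamma\leq0$ is fixed and $\Theta=\Theta(\gamma)$. Since $\Theta\leq\Theta_0<1$, we can set
\[
k=\sqrt{1-\Theta}>0\,.
\]

\subsection{De Gennes model}\label{sec:model}
By \cite[Theorem~II.2]{K-jmp}, the infimum over $\zeta$ in \eqref{eq:Theta} is attained exactly at $\xi=\sqrt{\Theta+\gamma^2}$. Let $\varphi>0$ be the corresponding normalized ground state. It solves $-\varphi''+(t-\xi)^2\varphi=\Theta\varphi$ with $\varphi'(0)=\gamma\varphi(0)$. The function
\[
a(t)=-\frac{\varphi'(t)}{\varphi(t)}-(t-\xi)\qquad(t\geq0)
\]
therefore satisfies
\begin{equation}\label{eq:riccati}
a'=a^2+2(t-\xi)a-k^2,\qquad a(0)=g_0:=\xi-\gamma,\qquad a'(0)=-1\,.
\end{equation}
The last equality is the relation $\xi^2=\Theta+\gamma^2$.

We use the integral representation of parabolic cylinder functions. For integers $j\geq0$, let
\[
Z_j(t)=\int_0^{+\infty}s^{j-1+k^2/2}\,\ee^{-(t-\xi)s-s^2/4}\dd s\,.
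\]
Then $Z_j'=-Z_{j+1}$, and $Z_j\sim c_jt^{-j-k^2/2}$ as $t\to+\infty$, with $c_j>0$. An integration by parts gives $Z_2+2(t-\xi)Z_1=k^2Z_0$. It follows that $\varphi$ is a multiple of $\ee^{-(t-\xi)^2/2}Z_0$, and that
\begin{equation}\label{eq:aZ}
a=\frac{Z_1}{Z_0}\,,\qquad \frac{k^2}{a}=2(t-\xi)+\frac{Z_2}{Z_1}\,,\qquad -\frac{a'}{a}=\frac{Z_2}{Z_1}-\frac{Z_1}{Z_0}\,.
\end{equation}
The Cauchy--Schwarz inequality gives $(Z_{j+1}/Z_j)'<0$. Thus $a>0$ and $a'<0$, and we can define on $[0,+\infty)$ the smooth functions
\begin{equation}\label{eq:functions}
h=-\frac{a}{a'}\,,\quad g=\sqrt{ah}\,,\quad \eta=-\frac{g'}{g}\,,\quad \sigma=1-\frac{k^2}{2g^2}\,,\quad m=\eta+2\sigma h-\gamma\,.
\end{equation}

\begin{proposition}\label{prop:model}
We have $g(0)=h(0)=g_0$ and $m(0)=2g_0$. On $[0,+\infty)$,
\begin{equation}\label{eq:identities}
1+g^2-2\sigma h^2=2h\eta=-m',
\end{equation}
and
\begin{equation}\label{eq:signs}
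0<\sigma<1,\qquad g\leq g_0\leq h,\qquad 0<\eta<m\leq 2g\,.
\end{equation}
\end{proposition}

\begin{proof}
The values $g(0)$ and $h(0)$ follow from \eqref{eq:riccati}. We write $d=t-\xi$.

1. Let $\ell=1/h$. By \eqref{eq:riccati}, $\ell=k^2/a-a-2d$, and differentiation gives
\begin{equation}\label{eq:ell}
\ell'=(a+k^2/a)\,\ell-2\,.
\end{equation}
Since $a=g^2/h$, these two relations read
\[
k^2h^2/g^2=1+g^2+2dh\,,\qquad h'=2\sigma h^2-g^2\,.
\]
Together they imply $1+h'+2g^2=2h(h-d)$. The logarithmic derivative of $g^2=ah$ gives $h'=1-2h\eta$, which proves the first equality in \eqref{eq:identities}. Next,
\[
2h(\eta+2\sigma h)=(1-h')+2(h'+g^2)=2h(h-d)\,.
\]
Hence $m=h+g_0-t$, so that $m(0)=2g_0$ and $m'=h'-1=-2h\eta$.

2. Let $B=1/a$, so that $B'=g^{-2}$. The second formula in \eqref{eq:aZ} gives $k^2B'<2$, and thus $0<\sigma<1$. Differentiating $B'=k^2B^2-2dB-1$ twice, and using $(a\varphi)'=(d-k^2B)a\varphi$, we find
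\[
\bigl(a^2\varphi^2B''\bigr)'=2a^2\varphi^2(k^2B'-2)B'<0\,.
\]
The function $a^2\varphi^2B''$ tends to $0$ at infinity, because $B''$ grows at most polynomially. Hence $B''>0$. This means that $\eta>0$, and so $g\leq g_0$.

3. We show that $\ell'<0$. By \eqref{eq:ell},
\[
\ell''=(a+k^2/a)\,\ell'+\ell^2(k^2/a-a)\,.
\]
Consequently, the derivative of $\psi=\ell'\exp\bigl(-\int_0^t(a+k^2/a)\bigr)$ has the sign of $k-a$. Let $t_1=\inf\{t\geq0\colon a(t)\leq k\}$, which is finite since $a\to0$. On $[t_1,+\infty)$ the function $\psi$ is strictly increasing. It is negative there, for otherwise $\ell$ would eventually increase, whereas $0<\ell\to0$ by \eqref{eq:aZ}. If $t_1>0$, then $g_0>k$ and $\psi(0)=k^2/g_0^2-1<0$. As $\psi$ decreases on $[0,t_1]$, it is negative on this interval too. Therefore $h$ increases and $h\geq g_0$.

4. We have $m>\eta$ because $\gamma\leq0$. Finally, $m'=-2h\eta\leq-2g\eta=2g'$ and $m(0)=2g(0)$, so $m\leq2g$.
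\end{proof}

\subsection{The trial state}\label{sec:trial}
Until Subsection~\ref{sec:end}, $\Omega$ is smooth, bounded and simply connected. We orient $\Gamma$ counterclockwise, with arc length $s$ and unit tangent $\mathbf t$. We identify $\R^2$ with $\C$ and write
\[
\eb=(0,1)=\ii\,,\qquad \Nb(\theta)=(\cos\theta,\sin\theta)=\ee^{\ii\theta}.
\]
For vector fields, $X\cdot Y=\re(X\overline Y)$ and $\Div X=\re\bigl((\partial_1-\ii\partial_2)X\bigr)$. Let
\[
D=\nabla-\ii\Fb\,,\qquad D_\pm=D_1\pm\ii D_2\,,\qquad \mathfrak q(u)=\|Du\|_\Omega^2+\gamma\|u\|_\Gamma^2\,.
\]
Then $D_\mp D_\pm=D_1^2+D_2^2\pm1$, and
\begin{equation}\label{eq:leibniz}
(\partial_1-\ii\partial_2)(\bar uv)=\overline{D_+u}\,v+\bar u\,D_-v\,.
\end{equation}
In particular, the equation $-(D_1^2+D_2^2)u=\Theta u$ is equivalent to the system
\begin{equation}\label{eq:dirac}
D_+u=v\,,\qquad D_-v=k^2u\,.
\end{equation}
The next statement is a classical index computation (compare \cite{Vekua}).

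\begin{proposition}\label{prop:index}
For every $\psi\in C^\infty(\Gamma;\C)$, the system \eqref{eq:dirac} has a solution $u,v\in C^2(\overline\Omega)$ with $u\not\equiv0$ and $v=\ee^\psi u$ on $\Gamma$.
\end{proposition}

\begin{proof}
Consider the operator $(u,v)\mapsto(2\partial_{\bar z}u,2\partial_zv)$ from
\[
\{(u,v)\in H^4(\Omega)^2\colon v=\ee^\psi u\mbox{ on }\Gamma\}
\]
to $H^3(\Omega)^2$. We claim that it is onto and has a one-dimensional kernel.

Since $\Omega$ is simply connected, the harmonic extension of $\psi$ has the form $\psi_1+\overline{\psi_2}$, with $\psi_1,\psi_2$ holomorphic and smooth up to $\Gamma$. Replacing $(u,v)$ by $(\ee^{\psi_1}u,\ee^{-\overline{\psi_2}}v)$, we reduce the claim to $\psi=0$. An element of the kernel is then a holomorphic and an antiholomorphic function with the same trace, so both are equal to the same constant. Given $f_1,f_2\in H^3(\Omega)$, let $u_1=2\partial_z\Delta^{-1}f_1$ and $v_1=2\partial_{\bar z}\Delta^{-1}f_2$, where $\Delta$ is the Dirichlet Laplacian. Write the harmonic function with the trace of $v_1-u_1$ as $u_2-\overline{v_2}$, with $u_2,v_2\in H^4(\Omega)$ holomorphic. Then $(u_1+u_2,v_1+\overline{v_2})$ is a preimage of $(f_1,f_2)$. This proves the claim.

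The operator $(u,v)\mapsto(D_+u-v,D_-v-k^2u)$ is a compact perturbation of this one. It has index $1$, hence a non-trivial kernel. Finally, $u\equiv0$ would force $v\equiv0$.
\end{proof}

From now on, when a function $\tau\geq0$ of $x$ is given, the letters $a,g,h,\eta,\sigma,m$ stand for $a(\tau),g(\tau)$, and so on.

\begin{proposition}\label{prop:trial}
Let $\tau\in C^\infty(\overline\Omega)$ satisfy $0\leq\tau\leq T$. Set $\ob=\nabla\log g-2\sigma h\,\eb$, and assume that
\begin{equation}\label{eq:interior}
\Div\ob\leq2h\eta\quad\mbox{in }\Omega\,.
\end{equation}
Then, for every $\theta\in C^\infty(\Gamma;\R)$, there is $u\in C^2(\overline\Omega)$ with $\|u\|_\Omega=1$ and
\begin{multline}\label{eq:trial}
\mathfrak q(u)-\Theta+c_T\bigl\|\re(\bar u\,D_+u)\bigr\|^2_{L^1(\Omega)}\\
\leq\int_\Gamma\Bigl(\bigl(2g\Nb(\theta)-\ob\bigr)\cdot\nb+\gamma-\partial_s\theta\Bigr)|u|^2\dd s\,,
\end{multline}
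where $c_T=k^2\sigma(T)/g_0^2>0$.
\end{proposition}

\begin{proof}
Let $(u,v)$ be given by Proposition~\ref{prop:index} with $\psi=\log g+\ii\theta$, and normalize $u$. Thus $v=g\ee^{\ii\theta}u$ on $\Gamma$. By \eqref{eq:leibniz} and \eqref{eq:dirac}, $\Div(\bar uv)=|v|^2+k^2|u|^2$. Hence
\begin{equation}\label{eq:A}
\mathcal A:=\int_\Omega\bigl(|v|^2+k^2|u|^2\bigr)\dd x=\int_\Gamma g\,\Nb(\theta)\cdot\nb\,|u|^2\dd s\,.
\end{equation}

1. For a function $f$, introduce the vector fields
\[
\pb_+(f)=\bar f\,D_+f\,,\qquad \pb_-(f)=f\,\overline{D_-f}\,,\qquad \jb(f)=\tfrac12\bigl(\pb_-(f)-\pb_+(f)\bigr).
\]
We have $\pb_++\pb_-=\nabla|f|^2$, and $\jb(f)\cdot\nb=\im(\bar f\,\mathbf t\cdot Df)$ on $\Gamma$. By \eqref{eq:leibniz},
\[
\Div\jb(f)=\tfrac12|D_-f|^2-\tfrac12|D_+f|^2-|f|^2.
\]
Since $2|Du|^2=|D_+u|^2+|D_-u|^2$, we get $|Du|^2=|v|^2+|u|^2+\Div\jb(u)$. Therefore
\begin{equation}\label{eq:energy-u}
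\mathfrak q(u)-\Theta=\mathcal A+\int_\Gamma\bigl(\jb(u)\cdot\nb+\gamma|u|^2\bigr)\dd s\,.
\end{equation}

2. We estimate the boundary term by means of $v$. Let $\Jb=g^{-2}\bigl(\jb(v)+|v|^2\ob\bigr)$. The boundary condition gives
\begin{equation}\label{eq:J-boundary}
\Jb\cdot\nb=\jb(u)\cdot\nb+(\partial_s\theta+\ob\cdot\nb)|u|^2\quad\mbox{on }\Gamma.
\end{equation}
Write $\ob=\mathbf l+\mathbf y$, with $\mathbf l=\nabla\log g$ and $\mathbf y=-2\ii\sigma h$. Then
\begin{multline*}
g^2\Div\Jb=\tfrac12|D_-v|^2-\tfrac12|D_+v|^2+\mathbf y\cdot\pb_-(v)+(\mathbf y+2\mathbf l)\cdot\pb_+(v)\\
+(\Div\ob-1-2\,\mathbf l\cdot\ob)|v|^2.
\end{multline*}
We complete the squares, using $g^2/k^2-\frac12=\sigma g^2/k^2$ and $g^2=ah$. This yields
\begin{multline*}
g^2\bigl(k^{-2}|D_-v|^2+|v|^2-\Div\Jb\bigr)\\
=\frac{\sigma g^2}{k^2}\Bigl|D_-v-\frac{\ii k^2}{a}v\Bigr|^2+\frac12\bigl|D_+v-(\mathbf y+2\mathbf l)v\bigr|^2+\mathcal R\,|v|^2,
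\end{multline*}
where
\[
\mathcal R=1+g^2-\Div\ob-2\sigma(1-\sigma)h^2-\Bigl(\frac12|\mathbf y+2\mathbf l|^2-2\,\mathbf l\cdot\ob\Bigr).
\]
The last bracket equals $\frac12|\mathbf y|^2=2\sigma^2h^2$. By \eqref{eq:identities} and \eqref{eq:interior}, we obtain $\mathcal R=2h\eta-\Div\ob\geq0$. Dividing by $g^2$, inserting $D_-v=k^2u$ and integrating, we find
\begin{equation}\label{eq:J-bound}
\int_\Gamma\Jb\cdot\nb\dd s\leq\mathcal A-k^2\int_\Omega\sigma\,\bigl|u-\ii v/a\bigr|^2\dd x\,.
\end{equation}

3. We have $\sigma\geq\sigma(T)$ and $a\leq g_0$. Also $|\re(\bar uv)|\leq a\,|u|\,|u-\ii v/a|$, as one sees from the imaginary part of $\bar u(u-\ii v/a)$. By the Cauchy--Schwarz inequality, the term subtracted in \eqref{eq:J-bound} is at least $c_T\|\re(\bar uv)\|_{L^1(\Omega)}^2$. Combining \eqref{eq:A}--\eqref{eq:J-bound} gives \eqref{eq:trial}.
\end{proof}

\begin{remark}
In the half-plane $\{x_2>0\}$, the de Gennes state satisfies $D_+u=-\ii a(x_2)u$. It corresponds to $\tau=x_2$ and $\theta=-\pi/2$, and all the pointwise inequalities in step~2 are then equalities. This explains the choices in \eqref{eq:functions}.
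\end{remark}

\subsection{An auxiliary equation in a square}\label{sec:square}
After a translation, $\overline\Omega\subset(1,L-1)^2$ for some $L$. Let $\cS=(0,L)^2$, and let $\Sigma$ be its bottom side. Fix a smooth $\chi_0\colon\R\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,+\infty)$. Let $\varepsilon\in(0,1)$, and let $\chi\colon\R^2\to[0,1]$ be smooth, equal to $0$ on $\overline\Omega$ and to $1$ outside $(1,L-1)^2$. We set
\[
\kappa(x,t)=1-2\chi(x)\chi_0(t/\varepsilon)\,,\qquad w(t)=\eta(t)\exp\Bigl(-2\int_0^t\bigl(h(t')-g_0\bigr)\dd t'\Bigr).
\]
Note that $|\kappa|\leq1$, and that $\kappa=1$ if $x\in\overline\Omega$ or $t\leq0$.

\begin{proposition}\label{prop:square}
There is $T>0$, depending only on $L$ and $\gamma$, such that the problem
\begin{equation}\label{eq:square}
\begin{cases}
\Div\Bigl(\ee^{-2g_0x_2}\,w(\tau)\bigl(\kappa(x,\tau)\,\eb-\nabla\tau\bigr)\Bigr)=0&\mbox{in }\cS,\\
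\tau=0&\mbox{on }\Sigma,\\
\bigl(\kappa(x,\tau)\,\eb-\nabla\tau\bigr)\cdot\nb=0&\mbox{on the other sides}
\end{cases}
\end{equation}
has a solution $\tau\in C^\infty(\overline\cS)$ with $0\leq\tau\leq T$.
\end{proposition}

\begin{proof}
The value of $T$ is fixed in step~3. We replace $w$ by $w(0)$ for $t<0$ and by $w(T)$ for $t>T$. Let $\mathcal H=\{\phi\in H^1(\cS;\R)\colon\phi|_\Sigma=0\}$.

1. The change of unknown $U=\int_0^\tau w$ is bi-Lipschitz. With $K(x,U)=w(\tau)\kappa(x,\tau)$, the weak form of \eqref{eq:square} asks for $U\in\mathcal H$ such that
\begin{equation}\label{eq:weak}
\int_\cS\ee^{-2g_0x_2}\bigl(\nabla U-K(x,U)\,\eb\bigr)\cdot\nabla\phi\dd x=0\qquad(\phi\in\mathcal H).
\end{equation}
The function $K$ is bounded and continuous. Freezing its second argument and solving the linear problem defines a continuous map from $L^2(\cS)$ into a bounded subset of $\mathcal H$. Schauder's fixed point theorem gives a solution.

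2. Take $\phi=\max(-U,0)$. Since $K=w(0)$ where $U<0$,
\[
\int_\cS\ee^{-2g_0x_2}|\nabla\phi|^2\dd x=-w(0)\int_\cS\ee^{-2g_0x_2}\partial_2\phi\dd x\leq0\,,
\]
by an integration by parts in $x_2$. Hence $\phi=0$ and $\tau\geq0$.

3. For $t\geq0$, let $M(t)=|\{\tau>t\}|$ and $y(t)=\int_\cS(\tau-t)_+\dd x$. The test function $\phi=\int_t^{\max(\tau,t)}w^{-1}$ gives
\[
\int_{\{\tau>t\}}\ee^{-2g_0x_2}\bigl(|\nabla\tau|^2-\kappa\,\partial_2\tau\bigr)\dd x=0\,.
\]
By the Cauchy--Schwarz inequality, $\int_{\{\tau>t\}}|\nabla\tau|\dd x\leq\ee^{g_0L}M(t)$. The Sobolev inequality $\|\phi\|_{L^2}\leq C\|\nabla\phi\|_{L^1}$ on $\mathcal H$ then yields $y\leq C_0M^{3/2}$, where $C_0$ depends only on $L$ and $g_0$. Since $y'=-M$ almost everywhere, $(y^{1/3})'\leq-\frac13C_0^{-2/3}$ as long as $y>0$. Moreover $y(0)\leq C_0L^3$. Therefore $\tau\leq T:=3C_0L$, and the modification of $w$ plays no role.

4. Even reflections across the vertical sides extend $U$ to a periodic weak solution in the strip $\R\times(0,L)$, with a Dirichlet condition below and a conormal condition above. The extended $K$ is smooth on the range of $U$, because $\chi=1$ near $\partial\cS$. By the De Giorgi--Nash theorem, $U$ is H\"older continuous up to the boundary. Schauder estimates then improve $C^{j,\alpha}$ regularity to $C^{j+1,\alpha}$, for each $j\geq0$.
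\end{proof}

With this $\tau$, and with $\kappa=\kappa(x,\tau)$, we define on $\overline\cS$
\begin{equation}\label{eq:X}
\Pb=\eta\,(\kappa\,\eb-\nabla\tau)\,,\qquad \Xb=\Pb-m\,\eb=\nabla\log g-(m-\eta\kappa)\,\eb\,.
\end{equation}
Applying the divergence theorem to \eqref{eq:square}, we get
\begin{equation}\label{eq:zero-flux}
\int_0^L\Pb(x_1,0)\cdot\eb\dd x_1=0\,.
\end{equation}
The purpose of \eqref{eq:square} is that it produces one inequality inside $\Omega$ and another one outside.

\begin{proposition}\label{prop:two}~
\begin{enumerate}[\rm 1.]
\item On $\overline\Omega$ we have $\Xb=\ob+\gamma\eb$, and \eqref{eq:interior} holds.
\item There is a constant $C$, depending only on $L$ and $\gamma$, such that on $\overline\cS$
\begin{equation}\label{eq:exterior}
\Div\Xb+2|g\Xb-\nabla g|-4g^2\leq C\bigl(\varepsilon+\mathbf 1_{\{\chi<1\}}\bigr).
\end{equation}
\end{enumerate}
\end{proposition}

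\begin{proof}
The equation in \eqref{eq:square} says that $\Div\Pb=2\bigl(g_0\eb+(h-g_0)\nabla\tau\bigr)\cdot\Pb$. Since $m'=-2h\eta$ and $h\geq g_0$, we obtain
\begin{equation}\label{eq:divX}
\begin{aligned}
\Div\Xb&=2\eta\Bigl(g_0\kappa+(h-g_0)\bigl((1+\kappa)\partial_2\tau-|\nabla\tau|^2\bigr)\Bigr)\\
&\leq2\eta g_0\kappa+\tfrac12\eta(h-g_0)(1+\kappa)^2.
\end{aligned}
\end{equation}
On $\overline\Omega$ we have $\kappa=1$. The right-hand side is then $2h\eta$, and $m-\eta\kappa=2\sigma h-\gamma$. This proves the first item.

In general, $|g\Xb-\nabla g|=g(m-\eta\kappa)\leq g(2g-\eta\kappa)$, by \eqref{eq:X} and \eqref{eq:signs}. In view of \eqref{eq:divX}, the left-hand side of \eqref{eq:exterior} is at most
\[
2\eta(g_0-g)\kappa+\tfrac12\eta(h-g_0)(1+\kappa)^2.
\]
This is bounded, since $\tau\leq T$. It is $\cO(\varepsilon)$ where $\tau\leq\varepsilon$, since $g(0)=h(0)=g_0$. Where $\tau\geq\varepsilon$ and $\chi=1$, we have $\kappa=-1$ and it is non-positive.
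\end{proof}

\subsection{Transport of the phase}\label{sec:phase}
We now look for a real-valued $\theta$ that makes the right-hand side of \eqref{eq:trial} almost non-positive. Such a phase is explicit on $\partial\cS$, and \eqref{eq:exterior} allows us to carry it inward to $\Gamma$.

Let $G$ be a conformal map from $\{|z|>1\}$ onto $\C\setminus\overline\Omega$ fixing infinity. It extends to a smooth diffeomorphism of the closures. We take $\varepsilon$ so small that $G(\{1\leq|z|\leq1+\varepsilon\})\subset(1,L-1)^2$, and we choose $\chi$ equal to $1$ on $G(\{|z|\geq1+\varepsilon\})$. Let
\[
\Vb(x,\theta)=2g\,\Nb(\theta)-\Xb\qquad(x\in\overline\cS,\ \theta\in\R).
\]

\begin{proposition}\label{prop:phase}
There is $\theta\in C^\infty(\Gamma;\R)$ such that
\[
\Vb(x,\theta)\cdot\nb-\partial_s\theta\leq C_\Omega\,\varepsilon\quad\mbox{on }\Gamma,
\]
where $C_\Omega$ does not depend on $\varepsilon$.
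\end{proposition}

\begin{proof}
1. Define $\theta_*$ on $\partial\cS$ by
\[
\theta_*(x_1,0)=-\frac\pi2+\int_0^{x_1}\Pb(x_1',0)\cdot\eb\dd x_1'\quad\mbox{on }\Sigma,\qquad\theta_*=-\frac\pi2\quad\mbox{elsewhere}.
\]
It is continuous by \eqref{eq:zero-flux}. On $\Sigma$ we have $\nb=-\eb$, $g=g_0$ and $m=2g_0$, so
\[
\Vb(x,\theta_*)\cdot\nb=2g_0\bigl(\Nb(\theta_*)\cdot\nb-1\bigr)+\Pb\cdot\eb\leq\Pb\cdot\eb\,.
\]
On the other sides, $\Nb(\theta_*)=-\eb$, $\Pb\cdot\nb=0$ and $\eb\cdot\nb\geq0$. There, $\Vb(x,\theta_*)\cdot\nb=(m-2g)\,\eb\cdot\nb\leq0$. With the counterclockwise orientation, we thus have
\begin{equation}\label{eq:outer}
\partial_s\theta_*\geq\Vb(x,\theta_*)\cdot\nb\quad\mbox{on each side of }\cS.
\end{equation}

2. Let $\pi_0\colon\R\to[0,L]$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$, to the identity on $[1,L-1]$ and to $L$ on $[L,+\infty)$. Put $\Pi(x)=(\pi_0(x_1),\pi_0(x_2))$. Choose $r_1>2$ so large that $G(\{|z|=r_1\})$ is a convex curve with $\overline\cS$ in its interior, and set
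\[
\Psi(r,\phi)=\Pi\bigl(G(r\ee^{\ii\phi})\bigr),\qquad1\leq r\leq r_1,\quad\phi\in\R/2\pi\Z\,.
\]
This smooth map into $\overline\cS$ does not depend on $\varepsilon$. With the notation $X\times Y=X_1Y_2-X_2Y_1$, it has the following properties:
\begin{itemize}
\item its Jacobian $\mathcal J=\partial_r\Psi\times\partial_\phi\Psi$ is non-negative;
\item $\Psi(1,\cdot)$ is a regular counterclockwise parametrization of $\Gamma$;
\item $\Psi(r_1,\cdot)$ runs once counterclockwise around $\partial\cS$, staying at each corner during an interval of positive length;
\item $\chi(\Psi(r,\phi))=1$ for $r\geq1+\varepsilon$.
\end{itemize}
For the last property, note that a point $\Pi(x)$ of $(1,L-1)^2$ must equal $x$.

3. The function $\theta_*(\Psi(r_1,\cdot))$ is smooth and periodic. Let $\vartheta(r,\phi)$ solve the ordinary differential equation
\[
\partial_r\vartheta=\Vb(\Psi,\vartheta)\times\partial_r\Psi\,,\qquad\vartheta(r_1,\phi)=\theta_*\bigl(\Psi(r_1,\phi)\bigr).
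\]
The right-hand side is smooth and bounded. Hence $\vartheta$ is defined for $1\leq r\leq r_1$, and it is smooth, real-valued and periodic in $\phi$. Set
\[
E=\partial_\phi\vartheta-\Vb(\Psi,\vartheta)\times\partial_\phi\Psi\,.
\]
Since $\Vb\times\mathbf t=\Vb\cdot\nb$, \eqref{eq:outer} gives $E(r_1,\cdot)\geq0$. Differentiation gives
\[
\partial_rE=(\partial_\theta\Vb\times\partial_r\Psi)\,E+\mathcal J\,\bigl(\partial_\theta\Vb\times\Vb-\Div_x\Vb\bigr).
\]
Here $|\partial_\theta\Vb|=2g\leq2g_0$ and $\partial_\theta\Vb\times\Vb=-2g\,\Nb\cdot\Vb$. Therefore
\[
\partial_\theta\Vb\times\Vb-\Div_x\Vb=\Div\Xb+2\Nb\cdot(g\Xb-\nabla g)-4g^2,
\]
which is at most $C(\varepsilon+\mathbf 1_{\{r<1+\varepsilon\}})$ by \eqref{eq:exterior}. Both $\mathcal J\geq0$ and the coefficient of $E$ are bounded independently of $\varepsilon$. Integrating this linear equation from $r_1$ down to $1$, we find $E(1,\cdot)\geq-C'\varepsilon$. It remains to define $\theta$ by $\theta(\Psi(1,\phi))=\vartheta(1,\phi)$.
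\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:main}}\label{sec:end}
Suppose first that $\Omega$ is smooth. By Proposition~\ref{prop:two} and since $\gamma\leq0$,
\[
\bigl(2g\Nb(\theta)-\ob\bigr)\cdot\nb+\gamma=\Vb\cdot\nb+\gamma(1+\eb\cdot\nb)\leq\Vb\cdot\nb\quad\mbox{on }\Gamma.
\]
For each $\delta>0$, Propositions~\ref{prop:trial} and~\ref{prop:phase} thus provide a normalized $u$ such that
\begin{equation}\label{eq:almost}
\mathfrak q(u)-\Theta+c_T\bigl\|\re(\bar u\,D_+u)\bigr\|_{L^1(\Omega)}^2\leq\delta\|u\|_\Gamma^2\,,
\end{equation}
where $c_T>0$ depends only on $L$ and $\gamma$.

Now let $\Omega$ be Lipschitz, with $\overline\Omega\subset(1,L-1)^2$. By \cite[Theorem~1.12]{Verchota}, it is approximated by smooth domains $\Omega_j\subset\Omega$ whose boundaries $\Gamma_j$ are homeomorphic to $\Gamma$, in the following sense. In a fixed finite family of charts, the $\Gamma_j$ are graphs of uniformly Lipschitz functions, which converge to those describing $\Gamma$ uniformly, and whose derivatives converge almost everywhere. The $\Omega_j$ are therefore simply connected, and their extension operators and trace inequalities are uniform in $j$. (If $\Omega$ is smooth, take $\Omega_j=\Omega$.)

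Let $u_j$ satisfy \eqref{eq:almost} on $\Omega_j$ with $\delta=1/j$. By the trace inequality $\|f\|_{\Gamma_j}^2\leq C\|f\|_{\Omega_j}\|f\|_{H^1(\Omega_j)}$, the $u_j$ have extensions that are bounded in $H^1(\cS)$. A subsequence converges to some $u$, weakly in $H^1(\cS)$ and strongly in $L^2(\cS)$, and $\|u\|_\Omega=1$. The same trace inequality and the density of smooth functions give $\|u_j\|_{\Gamma_j}\to\|u\|_\Gamma$. Moreover, $\bar u_jD_+u_j$ converges weakly in $L^1(\cS)$ to $\bar uD_+u$. By lower semicontinuity,
\begin{equation}\label{eq:limit}
\mathfrak q(u)-\Theta+c_T\bigl\|\re(\bar u\,D_+u)\bigr\|_{L^1(\Omega)}^2\leq0\,.
\end{equation}

Assume, for contradiction, that $\mu(\Omega,1,\gamma)\geq\Theta$. By \eqref{eq:limit}, $u$ is a ground state with eigenvalue $\Theta$. It is smooth in $\Omega$ and solves \eqref{eq:dirac} with $v=D_+u$. Furthermore, $\bar uv=\ii\psi$ with $\psi$ real. By \eqref{eq:leibniz},
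\[
\partial_1\psi=0\,,\qquad\partial_2\psi=|v|^2+k^2|u|^2.
\]
The sum and the product of $|v|^2$ and $k^2|u|^2$ are thus constant on every horizontal segment in $\Omega$. The continuous function $|u|^2$ takes at most two values on such a segment, so $\partial_1|u|^2=0$. Consequently,
\[
\im(\bar u\,D_2u)=\tfrac12\partial_1|u|^2-\re(\bar uv)=0\,.
\]
We test the eigenvalue equation with $\phi u$, where $\phi\in C^\infty(\R^2;\R)$, and take imaginary parts. This gives $\int_\Omega\im(\bar u\,D_1u)\,\partial_1\phi\dd x=0$. Since $\partial_1\phi$ is an arbitrary smooth function, $\im(\bar u\,D_1u)=0$ as well. On a disk where $u\neq0$ we obtain $\Fb=\nabla\arg u$, which contradicts $\curl\Fb=1$. Theorem~\ref{thm:main} is proved.\qed

\section{Applications}\label{sec:appl}

In this section $\Omega$ is a bounded simply connected Lipschitz domain and $b>0$ is arbitrary.

\subsection{The Steklov eigenvalue}
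Theorem~\ref{thm:main} gives $\mu(\Omega,b,-\hat\alpha)<0$. A corresponding ground state satisfies
\[
\|(-\ii\nabla-\Fb)u\|_\Omega^2<\hat\alpha\,b^{1/2}\|u\|_\Gamma^2\,,
\]
which proves Corollary~\ref{cor:steklov}.

\subsection{Comparison with the disk}
Let $\Omega^*$ be a disk with the same area as $\Omega$.

\begin{corollary}\label{cor:FH}
There is a universal constant $C$ such that, whenever $b|\Omega|\geq1$,
\[
\mu(\Omega,b,0)\leq\Bigl(1+\frac{C}{\sqrt{b|\Omega|}}\Bigr)\,\mu(\Omega^*,b,0)\,.
\]
\end{corollary}

\begin{proof}
The ratio $\mu(\Omega^*,b,0)/b$ is a positive continuous function of $b|\Omega|$. By \cite[Theorem~5.3.1]{FH-b}, it equals $\Theta_0+\cO\bigl((b|\Omega|)^{-1/2}\bigr)$ at infinity. We conclude by \eqref{eq:dG}.
\end{proof}

\subsection{The third critical field}
For a Ginzburg--Landau parameter $\varkappa>0$, the normal state is linearly unstable in the applied field $H$ when $\mu(\Omega,\varkappa H,0)<\varkappa^2$. The lower local critical field is \cite{FH-b}
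\[
\underline H^{\rm loc}_{C_3}(\varkappa)=\inf\{H>0\colon\mu(\Omega,\varkappa H,0)\geq\varkappa^2\}\,.
\]

\begin{corollary}
For every $\varkappa>0$, we have $\underline H^{\rm loc}_{C_3}(\varkappa)>\varkappa/\Theta_0$.
\end{corollary}

\begin{proof}
If $0<H\leq\varkappa/\Theta_0$, then $\mu(\Omega,\varkappa H,0)<\varkappa^2$ by \eqref{eq:dG}. By continuity, this persists for slightly larger $H$.
\end{proof}

\section{Domains with holes}\label{sec:holes}

In this section we prove Theorem~\ref{thm:holes}, with $b=1$ and $\gamma=0$. To first order, small round holes of density $p$ remove a fraction $p$ of the mass and a fraction $2p$ of the energy. They raise the Rayleigh quotient if they are placed where the energy density is small. We locate such a layer on the half-line, wrap it around a large disk, and then perforate it.

\subsection{A weighted half-line model}
We keep the notation of Subsection~\ref{sec:model}, so that $\xi^2=\Theta_0$, and we write $e_\zeta(f)=|f'|^2+(t-\zeta)^2|f|^2$. The function $-\varphi'/\varphi=a+t-\xi$ vanishes at $0$. Its derivative is $1+a'=1-g^2/h^2\in[0,1)$, so $0\leq-\varphi'/\varphi<t$ for $t>0$. At $t=\xi/2$, this gives $2e_\xi(\varphi)<\Theta_0\varphi^2$. Hence there are an open interval $I\Subset\R_+$ and a constant $c>2$ such that
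\begin{equation}\label{eq:layer}
c\int_Ie_\xi(\varphi)\dd t<\Theta_0\int_I\varphi^2\dd t\,.
\end{equation}
For small $p>0$, let $\alpha_p=1-cp\mathbf 1_I$, $\beta_p=1-p\mathbf 1_I$ and
\[
\Theta_p^*=\inf_{\zeta\in\R}\ \inf_{f\neq0}\frac{\int_0^{+\infty}\alpha_p\,e_\zeta(f)\dd t}{\int_0^{+\infty}\beta_p|f|^2\dd t}\,.
\]

\begin{proposition}\label{prop:weighted}
For all sufficiently small $p>0$, we have $\Theta_p^*>\Theta_0$.
\end{proposition}

\begin{proof}
Otherwise, along a sequence $p\to0$, there are $\zeta_p$ and normalized $f_p\geq0$ whose quotient is at most $\Theta_0+p^2$. Then $\int e_{\zeta_p}(f_p)\to\Theta_0$. The lowest Neumann eigenvalue of $-\partial_t^2+(t-\zeta)^2$ is simple, has its only minimum at $\xi$, and tends to $+\infty$ and to $1$ as $\zeta\to-\infty$ and $\zeta\to+\infty$ respectively \cite[Section~3.2]{FH-b}. Therefore $\zeta_p\to\xi$, and $f_p\to\varphi$ in the form norm. Since $\int e_{\zeta_p}(f_p)\geq\Theta_0$, the bound on the quotient implies
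\[
p\,\Theta_0\int_If_p^2\dd t-cp\int_Ie_{\zeta_p}(f_p)\dd t\leq p^2.
\]
Dividing by $p$ and passing to the limit contradicts \eqref{eq:layer}.
\end{proof}

We fix $p=\pi\rho^2$ with $\rho\in(0,1/2)$ so small that Proposition~\ref{prop:weighted} applies and
\begin{equation}\label{eq:Lambda}
\Lambda:=1+\frac{2p}{1-4\rho^2}\quad\mbox{satisfies}\quad\Lambda^{-1}\geq1-cp>0\,.
\end{equation}

\subsection{Large disks}
Let $B_R=\{|x|<R\}$, $t=R-|x|$ and
\[
\mu_R^*=\inf_{u\in H^1(B_R)}\frac{\int_{B_R}\alpha_p(t)|Du|^2\dd x}{\int_{B_R}\beta_p(t)|u|^2\dd x}\,.
\]

\begin{proposition}\label{prop:disk}
For all sufficiently large $R$, we have $\mu_R^*>\Theta_0$.
\end{proposition}

\begin{proof}
Let $t_0>2\sup I$. By the IMS formula, at the cost of an error $\cO(t_0^{-2})$ in the quotient, it suffices to consider functions supported in $\{t\geq t_0/2\}$ or in $\{t\leq t_0\}$. In the first case the weights equal $1$ and the function has compact support, so the quotient is at least $1$.

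In the second case we separate variables. The Jacobian is $r=R(1+\cO(t_0/R))$. For the angular momentum $n\in\Z$, and with $\zeta=R/2-n/R$, the potential is
\[
\Bigl(\frac nr-\frac r2\Bigr)^2=\frac{R^2}{r^2}\Bigl(t-\zeta-\frac{t^2}{2R}\Bigr)^2\geq\Bigl(1-\frac1R\Bigr)(t-\zeta)^2-\frac{t_0^4}{4R}\,.
\]
Letting $R\to+\infty$ and then $t_0\to+\infty$, we get $\liminf\mu_R^*\geq\min(1,\Theta_p^*)>\Theta_0$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:holes}}
We use the oscillating test functions of homogenization theory \cite{CSJP}, built from the coated disk of Hashin and Shtrikman \cite{HS}. Fix $R$ as in Proposition~\ref{prop:disk}, and let $\mathcal U=\{R-|x|\in I\}$. For each cell $\varepsilon(z+[-\frac12,\frac12]^2)$, $z\in\Z^2$, contained in $\mathcal U$, we remove from $B_R$ the closed disk of center $\varepsilon z$ and radius $\varepsilon\rho$. Let $\Omega_\varepsilon$ be the resulting domain.

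Suppose that $\mu(\Omega_\varepsilon,1,0)\leq\Theta_0$ along a sequence $\varepsilon\to0$. We extend normalized ground states $u_\varepsilon$ harmonically into the holes. By scaling in each cell, the extensions are bounded in $H^1(B_R)$. A subsequence converges to some $u$, weakly in $H^1$ and strongly in $L^2$. Since $\mathbf 1_{\Omega_\varepsilon}$ converges weak-$*$ to $\beta_p(t)$, we have $\int_{B_R}\beta_p(t)|u|^2\dd x=1$.

Let $S(r)$ be equal to $0$ for $r\leq\rho$, to $(1-\rho^2/r^2)/(1-4\rho^2)$ for $\rho\leq r\leq\frac12$, and to $1$ for $r\geq\frac12$. With $\nabla^\perp=(-\partial_2,\partial_1)$, let $\mathsf E$ be the $\Z^2$-periodic matrix whose columns on $[-\frac12,\frac12]^2$ are
\[
\nabla^\perp\bigl(-x_2S(|x|)\bigr)\quad\mbox{and}\quad\nabla^\perp\bigl(x_1S(|x|)\bigr).
\]
These columns are bounded and divergence free, and they vanish for $|x|<\rho$. The mean of $\mathsf E$ is the identity. The functions $x_jS(|x|)$ are harmonic for $\rho<|x|<\frac12$, and Green's formula shows that the mean of $\mathsf E^{\top}\mathsf E$ is
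\[
\Bigl(1-\frac\pi4+\frac\pi4\,\frac{1+4\rho^2}{1-4\rho^2}\Bigr)\mathrm{Id}=\Lambda\,\mathrm{Id}\,.
\]
For $W\in C_c^\infty(\mathcal U;\C^2)$, the field $W_\varepsilon=\mathsf E(x/\varepsilon)W$ vanishes in the holes. Hence
\[
\int_{\mathcal U\cap\Omega_\varepsilon}|Du_\varepsilon|^2\dd x\geq\int_{\mathcal U}\bigl(2\re\langle W_\varepsilon,Du_\varepsilon\rangle_{\C^2}-|W_\varepsilon|^2\bigr)\dd x\,.
\]
We integrate by parts in the term containing $\nabla u_\varepsilon$. No derivative of $\mathsf E$ appears, since its columns are divergence free. By the strong convergence of $u_\varepsilon$, the right-hand side tends to $\int_{\mathcal U}\bigl(2\re\langle W,Du\rangle_{\C^2}-\Lambda|W|^2\bigr)\dd x$. The supremum of this over $W$ is $\Lambda^{-1}\int_{\mathcal U}|Du|^2\dd x$. Using \eqref{eq:Lambda} in $\mathcal U$ and lower semicontinuity outside, we arrive at
\[
\Theta_0\geq\liminf_{\varepsilon\to0}\int_{\Omega_\varepsilon}|Du_\varepsilon|^2\dd x\geq\int_{B_R}\alpha_p(t)|Du|^2\dd x\geq\mu_R^*\,.
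\]
This contradicts Proposition~\ref{prop:disk}. Therefore $\mu(\Omega_\varepsilon,1,0)>\Theta_0$ for all small $\varepsilon$, which proves Theorem~\ref{thm:holes}.\qed

\begin{thebibliography}{99}

\bibitem{AQ} H. Ammari, J. Qiu.
\newblock On the Dirac Faber--Krahn conjecture.
\newblock arXiv:2610.08665 (2026).

\bibitem{BKS} H. Brezis, D. Kinderlehrer, G. Stampacchia.
\newblock Sur une nouvelle formulation du probl\`eme de l'\'ecoulement \`a travers une digue.
\newblock C. R. Acad. Sci. Paris S\'er. A {\bf 287} (1978), 711--714.

\bibitem{CSJP} D. Cioranescu, J. Saint Jean Paulin.
\newblock Homogenization in open sets with holes.
\newblock J. Math. Anal. Appl. {\bf 71} (1979), 590--607.

\bibitem{CLPS} B. Colbois, C. L\'ena, L. Provenzano, A. Savo.
\newblock Geometric bounds for the magnetic Neumann eigenvalues in the plane.
\newblock J. Math. Pures Appl. {\bf 179} (2023), 454--497; arXiv:2305.02686.

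\bibitem{CLPS2} B. Colbois, C. L\'ena, L. Provenzano, A. Savo.
\newblock A reverse Faber--Krahn inequality for the magnetic Laplacian.
\newblock arXiv:2403.11336 (2024).

\bibitem{Foote} R.L. Foote.
\newblock Geometry of the Prytz planimeter.
\newblock Rep. Math. Phys. {\bf 42} (1998), 249--271.

\bibitem{FFGKS} S. Fournais, R.L. Frank, M. Goffeng, A. Kachmar, M. Sundqvist.
\newblock Counting negative eigenvalues for the magnetic Pauli operator.
\newblock Duke Math. J. {\bf 174} (2025).

\bibitem{FH-b} S. Fournais, B. Helffer.
\newblock Spectral Methods in Surface Superconductivity.
\newblock Progress in Nonlinear Differential Equations and Their Applications 77, Birkh\"auser (2010).

\bibitem{FH-ineq} S. Fournais, B. Helffer.
\newblock Inequalities for the lowest magnetic Neumann eigenvalue.
\newblock Lett. Math. Phys. {\bf 109} (2019), 1683--1700.

\bibitem{HS} Z. Hashin, S. Shtrikman.
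\newblock A variational approach to the theory of the effective magnetic permeability of multiphase materials.
\newblock J. Appl. Phys. {\bf 33} (1962), 3125--3131.

\bibitem{HKN} B. Helffer, A. Kachmar, F. Nicoleau.
\newblock Asymptotics for the magnetic Dirichlet-to-Neumann eigenvalues in general domains.
\newblock J. Funct. Anal. {\bf 290} (2026), art. no. 111449.

\bibitem{HKN-flux} B. Helffer, A. Kachmar, F. Nicoleau.
\newblock Flux effects on magnetic Laplace and Steklov eigenvalues in the exterior of a disk.
\newblock arXiv:2508.18119 (2025).

\bibitem{HL} B. Helffer, C. L\'ena.
\newblock Eigenvalues of the Neumann magnetic Laplacian in the unit disk.
\newblock J. Math. Phys. {\bf 66} (2025), art. no. 081513.

\bibitem{HN1} B. Helffer, F. Nicoleau.
\newblock On the magnetic Dirichlet to Neumann operator on the disk: strong diamagnetism and strong magnetic field limit.
\newblock J. Geom. Anal. {\bf 35} (2025), art. no. 178.

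\bibitem{K-jmp} A. Kachmar.
\newblock On the ground state energy for a magnetic Schr\"odinger operator and the effect of the De Gennes boundary condition.
\newblock J. Math. Phys. {\bf 47} (2006), art. no. 072106.

\bibitem{KS} A. Kachmar, M. Sundqvist.
\newblock Bound states for the magnetic Neumann Laplacian in planar sectors.
\newblock arXiv:2607.12600 (2026).

\bibitem{LS1} C. L\'ena, M. Sundqvist.
\newblock A magnetic eigenvalue bound in the disk.
\newblock arXiv:2605.24188 (2026).

\bibitem{LS2} C. L\'ena, M. Sundqvist.
\newblock Monotonicity and the de Gennes bound for the magnetic Neumann Laplacian in the disk.
\newblock arXiv:2609.08774 (2026).

\bibitem{SJdG} D. Saint-James, P.G. de Gennes.
\newblock Onset of superconductivity in decreasing fields.
\newblock Phys. Lett. {\bf 7} (1963), 306--308.

\bibitem{TW} Q. Tang, Z. Wang.
\newblock Strict Dirichlet P\'olya inequality for simply connected planar domains.
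\newblock arXiv:2610.13139 (2026).

\bibitem{Vekua} I.N. Vekua.
\newblock Generalized Analytic Functions.
\newblock Pergamon Press (1962).

\bibitem{Verchota} G. Verchota.
\newblock Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains.
\newblock J. Funct. Anal. {\bf 59} (1984), 572--611.

\end{thebibliography}
\end{document}
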